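# Nonlinear instability of Stokes waves and of generalized solitary water waves

Claude

*Autonomous unpublished manuscript*

**Abstract.** For the full water wave equations, we prove that every spectrally unstable periodic or solitary wave is nonlinearly unstable under localized perturbations. The amplitude, the depth and the surface tension (possibly zero) are arbitrary, and no spectral gap is needed. In particular, all small Stokes waves are nonlinearly unstable in three dimensions. We then prove that the generalized solitary waves of the capillary–gravity problem are nonlinearly transversely unstable, however small their ripples. This confirms a prediction of Haragus and Wahlén. We also settle the nonlinear question they left open for the fifth-order KP model.

## 1. Introduction

Haragus and Wahlén [HW] showed that the generalized solitary waves of a fifth-order KP model inherit a transverse spectral instability from their periodic tails. They left two problems: to treat the Euler equations, and to prove nonlinear instability. The obstacle in the second is that the unstable spectrum is essential. The same obstacle arises for localized perturbations of any periodic water wave, where in addition the equations are quasilinear.

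### Previous results

**Spectral instability.** The Benjamin–Feir instability of small Stokes waves was proved in [BM, NS, BMV]. Three-dimensional spectral instability was proved in deep water in [CNS, BMR], and in every finite depth in [JRSY]. With surface tension, transverse linear instability is known for classes of small periodic waves at fixed parameters [HTW], and for small solitary waves, including those with weak surface tension [GSW].

**Nonlinear instability.** For the full equations, the best results I know are the following.

- Rousset and Tzvetkov [RT] treat small solitary waves with strong surface tension.
- Chen and Su [CS] treat small Stokes waves in two-dimensional deep water, under perturbations of long period.
- Shatah and Zeng [SZ] construct unstable manifolds when surface tension is present and the linearized flow has an exponential dichotomy. This hypothesis fails when the real parts of the unstable spectrum fill an interval reaching zero.

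Localized perturbations of periodic waves have been treated for model equations [JLL]. I know of no nonlinear result for localized perturbations of periodic water waves, for three-dimensional Stokes waves, or for generalized solitary waves.

### Setting

The fluid occupies $\{-h<z<\eta(t,\mathbf x)\}$, where $0<h\le\infty$ and $\mathbf x=(x,y)\in\mathbb R^d$ with $d=2$. We also allow $d=1$, in which case $y$ and its dual variable $\ell$ are deleted. Gravity and surface tension are $g,\sigma\ge0$.

We work in the frame of the wave. Let $\Phi$ be the potential of the relative velocity and $\psi$ its surface trace. Put $G(\eta)\psi=(\Phi_z-\nabla\eta\cdot\nabla_{\mathbf x}\Phi)|_{z=\eta}$. The equations are

$$
\begin{aligned}
\eta_t&=G(\eta)\psi,\\
\psi_t&=-\frac{|\nabla\psi|^2}{2}+\frac{(G(\eta)\psi+\nabla\eta\cdot\nabla\psi)^2}{2(1+|\nabla\eta|^2)}-g\eta+\sigma\nabla\cdot\frac{\nabla\eta}{\sqrt{1+|\nabla\eta|^2}}+\text{const}.
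\end{aligned}\tag{1}
$$

A *line wave* is a stationary, $y$-independent solution $(\eta_*,\Phi_*)$ such that $\inf\eta_*>-h$ and $\eta_*,\nabla\Phi_*$ are bounded with all derivatives. It is *periodic* if $\eta_*,\nabla\Phi_*$ are $L$-periodic in $x$. It is *solitary* if it tends to a uniform stream $(0,-cx)$ as $|x|\to\infty$, in the sense that $\eta_*\to0$ and $\nabla(\Phi_*+cx)\to0$. Let $W$ be the surface value of $\partial_x\Phi_*$. If $\sigma=0$, we assume as usual that the surface has no stagnation: $\inf|W|>0$.

We write perturbed solutions as $(\eta,\psi)=(\eta_*,\psi_*)+u$, with $u=(\zeta,\varphi)$.

A periodic or solitary wave is *spectrally unstable* if the linearized equations have a solution $e^{\lambda_0t+i\mathbf k\cdot\mathbf x}v(x)\neq0$ with $\operatorname{Re}\lambda_0>0$ and $\mathbf k=(\xi,\ell)$ real. Here $v$ is smooth and $L$-periodic in the periodic case. In the solitary case $\xi=0$ and $v\in H^\infty(\mathbb R)$.

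A line wave is *nonlinearly unstable*, with rate $\gamma>0$, if for every $s\ge4$ there is $\kappa>0$ with the following property. For each $\delta\in(0,1)$, and $T=\gamma^{-1}\log(1/\delta)$, there is a solution with $u\in C([0,T];H^s(\mathbb R^d))$ and

$$
\|u(0)\|_{H^s}\le\delta,\qquad \|\zeta(T)\|_{L^\infty}\ge\kappa .
$$

Note that $\zeta(T)$ vanishes at infinity. So for $d=2$ the final surface is at uniform distance at least $\kappa/2$ from every $y$-independent surface. The instability is therefore orbital and transverse.

### Results

**Theorem 1.** *Consider a spectrally unstable periodic or solitary wave of any amplitude, with $\sigma\ge0$, $0<h\le\infty$ and $d\in\{1,2\}$. Let $0<\gamma<\operatorname{Re}\lambda_0$, $s\ge4$ and $r>0$. Then (1) has a solution with $u\in C((-\infty,0];H^s(\mathbb R^d))$ such that*
$$\|u(t)\|_{H^s}\le re^{\gamma t},\qquad \zeta(0)\ne0 .$$
*In particular, the wave is nonlinearly unstable with rate $\gamma$.*

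Combining this with the spectral results of [JRSY, CNS] and [BM, NS, BMV] gives:

**Corollary 2.** *For every depth $0<h\le\infty$ and wave number $k$, all pure gravity Stokes waves of sufficiently small nonzero amplitude are nonlinearly unstable for $d=2$. They are nonlinearly unstable for $d=1$ if $h=\infty$ or $kh$ exceeds the Benjamin–Feir threshold $\approx1.363$.*

Theorem 1 also applies to the linearly unstable solitary waves of [GSW].

Call a periodic wave a *tail* of a line wave if some sequence of $x$-translates of $(\eta_*,\nabla\Phi_*)$ converges to it locally uniformly.

**Theorem 3.** *Let $\sigma>0$. Every line wave with a spectrally unstable periodic tail is nonlinearly unstable.*

Let $\Omega(\nu)=\sqrt{(g+\sigma\nu^2)\,\nu\tanh h\nu}$.

**Theorem 4.** *Let $d=2$, $\sigma>0$, $h<\infty$, $k>0$ and $c=\Omega(k)/k$. Assume*
$$2\Omega(k/2)<\Omega(k),\tag{2}$$
*which holds whenever $c^2\ge gh$. There is $\epsilon_0>0$ such that the following holds. Take any periodic wave with nonconstant $\eta_*$, whose gravity, surface tension, depth and wave number are within $\epsilon_0$ of $(g,\sigma,h,k)$, and which satisfies*
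$$\|\eta_*\|_{C^6}+\|\psi_*'+c\|_{C^6}<\epsilon_0 .$$
*This wave is spectrally unstable. Hence every line wave having it as a tail is nonlinearly unstable.*

The generalized solitary waves of [B, S, IK, Lo] exist for $0<\sigma<gh^2/3$ and speeds slightly above $\sqrt{gh}$. Their tails are small periodic waves, with wave number near the positive root of $\Omega(k)=k\sqrt{gh}$. Theorem 4 is uniform near $c^2=gh$ and requires no lower bound on the ripple. Thus **all sufficiently small generalized solitary water waves with nonzero ripple are nonlinearly transversely unstable**, including those whose ripples are exponentially small.

Section 7 treats the model of [HW]. We do not estimate $\kappa$ in terms of the wave amplitude.

### Method

We seek solutions of the form $u(t)=\int e^{\lambda t}f(\lambda)\,d^2\lambda$. The temporal frequency $\lambda$ and the transverse frequency $\ell$ are confined to a cone $|\lambda|,|\ell|\le m\operatorname{Re}\lambda$. The cone is closed under addition, so the nonlinearity preserves it. Inside the cone, the resolvent recovers all the derivatives lost by the nonlinearity. Theorem 1 then follows from the contraction principle, without energy or semigroup estimates.

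Expansions in exponentials go back to Lyapunov and Poincaré, and the use of an almost fastest mode is as in Grenier [Gr]. The change of unknown in Section 5 follows the quasilinearization idea of [SZ]. The mechanism in Theorem 4 is the three-wave resonance of McGoldrick and Hasselmann [M, H].

## 2. The vector field

For integers $j\ge0$ set

$$
Y_j=H^j\times H^j\quad(\sigma=0),\qquad Y_j=H^{1+3j/2}\times H^{1/2+3j/2}\quad(\sigma>0),
$$

with norm $\|\cdot\|_j$. Spaces are complexified when necessary. Fix a line wave and write (1) as $u_t=F(u)$.

To define $F$ precisely, let $h_0=h$ if $h<\infty$, and fix $h_0>\|\eta_*\|_\infty$ otherwise. Parametrize the fluid above $z=-h_0$ by $(\mathbf x,\theta)\in S=\mathbb R^d\times(-1,0)$, through

$$
z=\rho(\mathbf x,\theta)=\eta_*+\theta(\eta_*+h_0)+\chi(\theta\langle D\rangle)\zeta .
$$

Here $\chi\in C_c^\infty(-\frac12,\frac12)$ and $\chi(0)=1$. The last term is bounded from $H^r$ to $H^{r+1/2}(S)$ and vanishes near $\theta=-1$. Laplace's equation becomes $\operatorname{div}(\mathsf M\nabla\tilde\Phi)=0$, where

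$$
\mathsf M=\begin{pmatrix}\rho_\theta I&-\nabla_{\mathbf x}\rho\\-\nabla_{\mathbf x}\rho^{T}&(1+|\nabla_{\mathbf x}\rho|^2)/\rho_\theta\end{pmatrix}.
$$

Stars denote values at $u=0$.

Let $\mathsf b=0$ if $h<\infty$ and $\mathsf b=|D|$ if $h=\infty$. In the latter case, $\mathsf b$ accounts for the finite-energy harmonic extension below $z=-h_0$. Let $p=\mathcal S(f,\varphi)$ solve

$$
\operatorname{div}(\mathsf M_*\nabla p+f)=0,\qquad p|_{\theta=0}=\varphi,\qquad e_\theta\cdot(\mathsf M_*\nabla p+f)=\mathsf b\,p\ \text{ at }\theta=-1. \tag{3}
$$

The weak form is coercive, by Poincaré's inequality in $\theta$ and $\mathsf b\ge0$. Tangential difference quotients commute with $\mathsf b$. Standard elliptic regularity and interpolation therefore show that

$$
\mathcal S:H^q(S)\times H^{q+1/2}(\mathbb R^d)\to H^{q+1}(S)\quad\text{is bounded for all }q\ge0 .
$$

The perturbed potential is $\tilde\Phi_*+p$, where

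$$
p=\mathcal S(f,\varphi),\qquad f=(\mathsf M-\mathsf M_*)(\nabla\tilde\Phi_*+\nabla p),\qquad G(\eta)\psi=e_\theta\cdot(\mathsf M_*\nabla p+f)|_{\theta=0}. \tag{4}
$$

Deleting $\tilde\Phi_*$ from (4) gives the usual Dirichlet–Neumann operator $G=G(\eta)$ on Sobolev spaces.

For two line waves, with solution operators $\mathcal S$ and $\mathcal S'$, subtraction gives

$$
(\mathcal S-\mathcal S')(f,\varphi)=\mathcal S\big((\mathsf M_*-\mathsf M_*')\nabla\mathcal S'(f,\varphi),\,0\big). \tag{5}
$$

**Lemma 1.** *(a) For $j\ge2$, $F$ is analytic from a neighbourhood of $0$ in $Y_{j+1}$ to $Y_j$. It commutes with translations in $y$, and $F(0)=0$.*

*(b) Let $(V,B)$ be the horizontal and vertical velocity at the surface, and put $\mathsf T(\dot\zeta,\dot\varphi)=(\dot\zeta,\dot\varphi-B\dot\zeta)$. Then $A(u):=DF(u)$ satisfies*

$$
\mathsf TA(u)\mathsf T^{-1}=\begin{pmatrix}-\nabla\cdot(V\,\cdot)&G\\-\mathfrak a+\sigma\nabla\cdot\mathsf K\nabla&-V\cdot\nabla\end{pmatrix}, \tag{6}
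$$

*where $\mathfrak a=g+V\cdot\nabla B$, and $\mathsf K>0$ is the Hessian of $\sqrt{1+|\cdot|^2}$ at $\nabla\eta$.*

*(c) If $\sigma>0$, $n\ge3$ and $0\le j<n$, then $u\mapsto A(u)$ is analytic from a neighbourhood of $0$ in $Y_n$ to $\mathcal L(Y_{j+1},Y_j)$.*

*Proof.* (a) For $r\ge3$, the space $H^{r-1/2}(S)$ is an algebra, and it acts by multiplication on $H^q(S)$ for $0\le q\le r-\frac12$. Hence $\mathsf M-\mathsf M_*\in H^{r-1/2}(S)$ is analytic in small $\zeta\in H^r$, and (4) is solved by a Neumann series. Taking traces, $G(\eta)\psi\in H^{r-1}$ is analytic in $u\in H^r\times H^r$. The remaining terms of (1) are handled by the algebra property.

(b) The variation of the potential is harmonic, with trace $\dot\varphi-B\dot\zeta$. This gives the standard formula [La, Ch. 3]
$$\dot F_1=G(\dot\varphi-B\dot\zeta)-\nabla\cdot(V\dot\zeta).$$
Differentiating the second equation of (1) gives
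$$\dot F_2=B\dot F_1-V\cdot\nabla\dot\varphi+BV\cdot\nabla\dot\zeta-g\dot\zeta+\sigma\nabla\cdot\mathsf K\nabla\dot\zeta .$$
These two identities are (6).

(c) The case $j=n-1$ follows from (a). The Neumann series also shows that $G\in\mathcal L(H^{q+1},H^q)$ is analytic in $\zeta\in H^r$, for $-\frac12\le q\le r-1$. So the case $j=0$ follows from (6). The other cases follow by interpolation. ∎

When $\sigma>0$, we split the matrix in (6) as $A_0+A_1$, where

$$
A_0=\begin{pmatrix}0&Q\\-P&0\end{pmatrix},\qquad A_1=\begin{pmatrix}-\nabla\cdot(V\,\cdot)&-\langle D\rangle^{-1}\\1-\mathfrak a&-V\cdot\nabla\end{pmatrix}, \tag{7}
$$

with $P=1-\sigma\nabla\cdot\mathsf K\nabla$ and $Q=G+\langle D\rangle^{-1}$. Since $(G\phi,\phi)$ is the Dirichlet integral of the harmonic extension of $\phi$, the trace theorem gives

$$
\mathcal E(\dot\zeta,\phi):=(P\dot\zeta,\dot\zeta)+(Q\phi,\phi)\simeq\|\dot\zeta\|_{H^1}^2+\|\phi\|_{H^{1/2}}^2 .
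$$

The operator $A_0$ is skew-symmetric for $\mathcal E$.

## 3. The resolvent in a cone

Let $A=A(0)$. Let $Y_j^b\subset Y_j$ be the subspace of functions whose Fourier transform in $y$ is supported in $[-b,b]$.

**Lemma 2.** *Given $j\ge0$ and $m\ge1$, there are $\Lambda,C>0$ with the following property. If $\operatorname{Re}\lambda\ge\Lambda$ and $|\lambda|\le b:=m\operatorname{Re}\lambda$, then*
$$\lambda-A:Y_{j+1}^b\to Y_j^b$$
*has an inverse of norm at most $C$. If $\sigma>0$, the restriction on frequencies is unnecessary.*

*Proof.* At $u=0$, the map $\mathsf T$ is an isomorphism of each $Y_j$ and preserves $Y_j^b$. So we may work with (6).

*Case $\sigma=0$.* Here $V=(W,0)$. The transport operators $D_1=\partial_x(W\,\cdot)$ and $D_2=W\partial_x$ generate groups on $H^j$ that commute with $y$-translations. So, for large $\operatorname{Re}\lambda$, the resolvents $R_i=(\lambda+D_i)^{-1}$ have norm at most $C/\operatorname{Re}\lambda$ on $H^j$.

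Let $f$ have $y$-frequencies in $[-b,b]$, and put $w=R_if$. Then
$$\|\lambda w\|_{H^j}+\|\partial_yw\|_{H^j}\le Cm\|f\|_{H^j}.$$
Since $\inf|W|>0$, the equation $D_iw=f-\lambda w$ also bounds $\partial_xw$. Thus

$$
|\lambda|\,\|R_if\|_{H^j}+\|R_if\|_{H^{j+1}}\le C\|f\|_{H^j}. \tag{8}
$$

The resolvent equation with right side $(f_1,f_2)$ is equivalent to

$$
\phi=R_2(f_2-\mathfrak a\zeta),\qquad (1+R_1GR_2\mathfrak a)\zeta=R_1(f_1+GR_2f_2).
$$

By (8), $GR_2$ is uniformly bounded on this subspace of $H^j$, so $R_1GR_2\mathfrak a$ has norm $O(|\lambda|^{-1})$. For large $\Lambda$ there is therefore a unique solution $\zeta\in H^j$, with a uniform bound. Now (8) bounds first $\phi$, and then $\zeta=R_1(f_1+G\phi)$, in $H^{j+1}$.

*Case $\sigma>0$.* By coercivity and elliptic regularity (for $Q$, that of the Neumann problem), $A_0:Y_{i+1}\to Y_i$ is an isomorphism for every $i\ge0$. Hence $A_0$ is skew-adjoint on $Y_j$ for the equivalent norm $\mathcal E(A_0^j\,\cdot)^{1/2}$. It follows that, for $1\le|\lambda|\le m\operatorname{Re}\lambda$,

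$$
|\lambda|\,\|(\lambda-A_0)^{-1}f\|_j+\|(\lambda-A_0)^{-1}f\|_{j+1}\le C\|f\|_j .
$$

The operator $A_1$ loses only one derivative, so $\|A_1U\|_j\le C\|U\|_{j+1}^{2/3}\|U\|_j^{1/3}$. Thus $A_1(\lambda-A_0)^{-1}$ has norm $O(|\lambda|^{-1/3})$ on $Y_j$. A Neumann series finishes the proof. ∎

Now suppose that the wave is periodic or solitary. Let $Z_j$ be the analogue of $Y_j$ over $\mathbb R/L\mathbb Z$ or $\mathbb R$, respectively. The fibre operator
$$A_{\mathbf k}=e^{-i\mathbf k\cdot\mathbf x}Ae^{i\mathbf k\cdot\mathbf x}:Z_{j+1}\to Z_j$$
is obtained by replacing $\nabla_{\mathbf x}$ with $\nabla_{\mathbf x}+i\mathbf k$ in (3) and (6). In the periodic case $\xi$ matters only modulo $2\pi/L$. In the solitary case $\xi=0$.

Problem (3) remains coercive for every $\mathbf k$. Its operators, including $|D+\mathbf k|$, are norm continuous in $\mathbf k$. Hence so is $A_{\mathbf k}$.

The Bloch–Fourier transform identifies $Y_j^b$ with the $Z_j$-valued $L^2$ functions on a compact box of parameters $\mathbf k$ with $|\ell|\le b$. The norms are equivalent, uniformly for bounded $b$. By continuity, $\lambda-A:Y^b_{j+1}\to Y_j^b$ is invertible exactly when all the corresponding fibres are. In particular, Lemma 2 shows that $\lambda-A_{\mathbf k}$ is invertible for large real $\lambda$, and consequently that eigenvectors are smooth.

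**Lemma 3.** *For $j\ge1$, the spectrum of $A_{\mathbf k}$ on $Z_j$ in $\{\operatorname{Re}\lambda>0\}$ consists of isolated eigenvalues.*

*Proof.* In the periodic case the resolvent is compact.

In the solitary case, let $A^\flat$ be the linearization at the limiting uniform stream. Its symbol at frequency $(\xi,\ell)$ is

$$
\begin{pmatrix}ic\xi&\nu\tanh h\nu\\-g-\sigma\nu^2&ic\xi\end{pmatrix},\qquad \nu=\sqrt{\xi^2+\ell^2}, \tag{9}
$$

with eigenvalues $i(c\xi\pm\Omega(\nu))$. Inverting this matrix shows that $\lambda-A^\flat_{\mathbf k}:Z_{j+1}\to Z_j$ is invertible for $\operatorname{Re}\lambda>0$. When $\sigma=0$ this uses $c\neq0$, which follows from $\inf|W|>0$.

The coefficients of the two problems differ by functions that tend to zero with all derivatives as $|x|\to\infty$. By (5), (6) and Rellich's theorem, $A_{\mathbf k}-A^\flat_{\mathbf k}:Z_{j+1}\to Z_{j-1}$ is compact. For large $\Lambda$, the resolvent difference
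$$(\Lambda-A_{\mathbf k})^{-1}(A_{\mathbf k}-A_{\mathbf k}^\flat)(\Lambda-A^\flat_{\mathbf k})^{-1}$$
is therefore compact on $Z_j$. Hence $\lambda-A_{\mathbf k}$ is Fredholm for $\operatorname{Re}\lambda>0$, and the analytic Fredholm theorem applies. ∎

## 4. Proof of Theorem 1

Fix an integer $j\ge s$.

### Step 1. Choice of the cone

Choose $m_0$ so large that the given unstable mode belongs to

$$
\Sigma=\{(\lambda,\mathbf k):\ \lambda\in\operatorname{spec}A_{\mathbf k},\ \max(|\lambda|,|\ell|)<m_0\operatorname{Re}\lambda\}.
$$

By Lemma 2, $\gamma_*=\sup_\Sigma\operatorname{Re}\lambda$ is finite. Increasing $\gamma$ strengthens the bound to be proved, so we may assume $\gamma_*/2<\gamma<\gamma_*$.

Pick $(\lambda_1,\mathbf k_1)\in\Sigma$ with $\operatorname{Re}\lambda_1>\gamma$. Then pick $m<m_0$ with $\max(|\lambda_1|,|\ell_1|)<m\operatorname{Re}\lambda_1$. Put

$$
b(\lambda)=m\operatorname{Re}\lambda,\qquad \Gamma_\alpha=\{\lambda:\operatorname{Re}\lambda\ge\alpha,\ |\lambda|\le b(\lambda)\}.
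$$

We claim that

$$
\|(\lambda-A)^{-1}\|_{Y_j^{b(\lambda)}\to Y_{j+1}^{b(\lambda)}}\le C\qquad\text{for all }\lambda\in\Gamma_{2\gamma}. \tag{10}
$$

For $\operatorname{Re}\lambda\ge\Lambda$ this is Lemma 2. The remaining pairs $(\lambda,\mathbf k)$ with $|\ell|\le b(\lambda)$ form a compact set. On it $\lambda-A_{\mathbf k}$ is invertible, because $m<m_0$ and $2\gamma>\gamma_*$. Continuity gives a uniform bound, which proves (10).

Let $\mathcal M_{i,\alpha}$ be the Banach space of those $f\in L^1(\Gamma_\alpha;Y_i)$, with respect to area measure, for which $f(\lambda)\in Y_i^{b(\lambda)}$ almost everywhere. Extend such $f$ by zero to $\mathbb C$. For $t\le0$ define

$$
\check f(t)=\int e^{\lambda t}f(\lambda)\,d^2\lambda,\qquad\text{so that}\qquad\|\check f(t)\|_i\le e^{\alpha t}\|f\|_{\mathcal M_{i,\alpha}}. \tag{11}
$$

Call $f$ *real* if $f(\bar\lambda)=\overline{f(\lambda)}$. In that case $\check f$ is real.

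### Step 2. A localized linear solution

Let $v$ be an eigenvector of $A_{\mathbf k_1}$ for $\lambda_1$. Its first component is nonzero. Otherwise $v=(0,\varphi)$, and the first row of (6) gives $G_{\mathbf k_1}\varphi=0$. The Dirichlet integral then vanishes, so $(\nabla+i\mathbf k_1)\varphi=0$. The second row gives $\lambda_1\varphi=0$, a contradiction.

By Lemma 3, we can choose a closed disc around $\lambda_1$ that contains no other spectrum of $A_{\mathbf k_1}$, and a closed annulus $\mathcal A$ centred at $\lambda_1$ inside it. Take the disc and a ball $\mathcal B$ of parameters around $\mathbf k_1$ so small that, on $\mathcal A\times\overline{\mathcal B}$,

- $\lambda-A_{\mathbf k}$ is invertible;
- $\lambda\in\Gamma_\gamma$ and $|\ell|\le b(\lambda)$.

Define

$$
q(\lambda)=\int_{\mathcal B}e^{i\mathbf k\cdot\mathbf x}(\lambda-A_{\mathbf k})^{-1}v\,d\mathbf k,\qquad u_1(t)=\frac1{2\pi i}\oint e^{\lambda t}q(\lambda)\,d\lambda ,
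$$

where the contour is any circle in $\mathcal A$ centred at $\lambda_1$. For a solitary wave with $d=1$, the $\mathbf k$-integral is omitted.

By Plancherel's theorem, $q(\lambda)\in Y_{j+1}^{b(\lambda)}$. Since $(\lambda-A)q(\lambda)$ is independent of $\lambda$, Cauchy's theorem gives $\partial_tu_1=Au_1$. The transform of $u_1(0)$ is continuous on $\mathcal B$ and equals $v$ at $\mathbf k_1$. So the first component of $u_1(0)$ is nonzero.

Averaging over the radius of the circle gives $u_1=\check f_1$ with $f_1\in\mathcal M_{j+1,\gamma}$. Replacing $u_1$ by its real or imaginary part, we may assume in addition that $f_1$ is real.

### Step 3. The nonlinearity preserves the cone

By Lemma 1,
$$F(u)=Au+\sum_{n\ge2}N_n(u,\dots,u),$$
where the symmetric multilinear maps $N_n:Y_{j+1}^{\times n}\to Y_j$ have norm at most $C^n$ and commute with $y$-translations.

If $U_i\in Y_{j+1}^{b_i}$, the Leibniz rule gives

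$$
\|\partial_y^pN_n(U_1,\dots,U_n)\|_j\le C^n(b_1+\dots+b_n)^p\prod_i\|U_i\|_{j+1}\qquad\text{for all }p\ge0 .
$$

Letting $p\to\infty$ shows that $N_n(U_1,\dots,U_n)\in Y_j^{b_1+\dots+b_n}$.

Define the convolution

$$
\mathcal N(f)(\lambda)=\sum_{n\ge2}\ \int_{\mu_1+\dots+\mu_n=\lambda}N_n\big(f(\mu_1),\dots,f(\mu_n)\big)\,d^2\mu_1\cdots d^2\mu_{n-1}.
$$

The function $b$ is additive, and a sum of two or more points of $\Gamma_\gamma$ lies in $\Gamma_{2\gamma}$. By Young's inequality, $\mathcal N$ therefore maps a small ball of $\mathcal M_{j+1,\gamma}$ into $\mathcal M_{j,2\gamma}$, and

$$
\|\mathcal N(f)-\mathcal N(f')\|\le C(\|f\|+\|f'\|)\,\|f-f'\| .\tag{12}
$$

By Fubini's theorem, the transform (11) of $\mathcal N(f)$ is $F(\check f)-A\check f$.

### Step 4. The fixed point

By (10), the operator $(\mathcal Rf)(\lambda)=(\lambda-A)^{-1}f(\lambda)$ is bounded from $\mathcal M_{j,2\gamma}$ to $\mathcal M_{j+1,2\gamma}\subset\mathcal M_{j+1,\gamma}$. Both $\mathcal R$ and $\mathcal N$ preserve reality. By (12), for small $\epsilon>0$ the map

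$$
f\mapsto\epsilon f_1+\mathcal R\mathcal N(f)
$$

is a contraction on the real ball of radius $2\epsilon\|f_1\|$ in $\mathcal M_{j+1,\gamma}$.

Write its fixed point as $f=\epsilon f_1+f_2$. Then $\lambda f_2=Af_2+\mathcal N(f)$ is integrable with values in $Y_j$. So we may differentiate $\check f_2$ under the integral, and $u=\check f$ solves $u_t=F(u)$ for $t\le0$. By (11),

$$
\|u(t)\|_{j+1}\le C\epsilon e^{\gamma t},\qquad\|u(t)-\epsilon u_1(t)\|_{j+1}\le C\epsilon^2e^{2\gamma t}.
$$

For small $\epsilon$, these estimates give the required bound and $\zeta(0)\ne0$.

Finally, take $r\le1$. The time translates $u(t-T)$ prove nonlinear instability, with $\kappa=\|\zeta(0)\|_{L^\infty}$. ∎

## 5. Proof of Theorem 3

In this section $\sigma>0$. We place the solution given by Theorem 1 far out in the tail, where it is an approximate solution, and then correct it.

**Lemma 4.** *For real $u$ in a small ball of $Y_3$, put $|U|_u^2=\mathcal E(\mathsf TU)$, with $\mathcal E$ and $\mathsf T$ evaluated at $u$. These norms are uniformly equivalent to $\|\cdot\|_0$ and depend in a Lipschitz way on $u$. Moreover,*
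$$\operatorname{Re}\langle A(u)U,U\rangle_u\le C_0|U|_u^2\qquad(U\in Y_1).$$

*Proof.* The first assertions follow from Section 2. In (7), $A_0$ contributes nothing to the real part, and the off-diagonal part of $A_1$ is bounded on $Y_0$. Integration by parts gives $|\operatorname{Re}(P\dot\zeta,\nabla\cdot(V\dot\zeta))|\le C\|\dot\zeta\|_{H^1}^2$. The term $(\langle D\rangle^{-1}\phi,V\cdot\nabla\phi)$ is bounded by $C\|\phi\|_{L^2}^2$.

For the remaining term, let $p$ be the flattened harmonic extension of $\phi$. Green's formula gives

$$
\operatorname{Re}(G\phi,V\cdot\nabla\phi)=\operatorname{Re}\int_S\mathsf M\nabla p\cdot\nabla\big(\chi(\theta)V\cdot\nabla_{\mathbf x}\bar p\big)=\frac12\int_S\chi V\cdot\nabla_{\mathbf x}(\mathsf M\nabla p\cdot\nabla\bar p)+O(\|\nabla p\|_{L^2}^2).
$$

One more integration by parts bounds this by $C\|\nabla p\|^2_{L^2}\le C\|\phi\|_{H^{1/2}}^2$. ∎

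We use Kato's linear theory [K, §§3–5] in the following form. Let $Y\subset X$ be Hilbert spaces with dense embedding, and let $\mathsf A(t)\in\mathcal L(Y,X)$ be norm continuous on $[0,T]$. Suppose that each $\mathsf A(t)$ generates a strongly continuous semigroup on both spaces. Suppose also that these semigroups are bounded by $e^{C_0\tau}$ in equivalent norms that are Lipschitz in $t$. Then $w_t=\mathsf A(t)w$ has an evolution operator, bounded on $X$ and on $Y$ in terms of $T$ and these constants, and Duhamel's formula holds.

**Proposition 5.** *Fix a line wave and $n\ge3$. There is $r>0$, and for every $T>0$ there are $\epsilon_T,C_T>0$, such that the following holds. Let $u^a$ be real, with*
$$\|u^a\|_{C^1([0,T];Y_{n+2})}\le r,\qquad \sup_t\|u^a_t-F(u^a)\|_{n+1}\le\epsilon\le\epsilon_T .$$
*Then $u_t=F(u)$ has a solution $u\in \operatorname{Lip}([0,T];Y_n)$ with $u(0)=u^a(0)$ and $\sup_t\|u-u^a\|_{n+1}\le C_T\epsilon$.*

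By translation invariance, the same constants serve for all translates of the wave.

*Proof.* Fix $\Lambda>C_0$ so large that $\Lambda-A:Y_{j+1}\to Y_j$ is invertible for all $j\le n$ (Lemma 2). For $i=n-1$ and $i=n$, the map $\Theta(u)=\Lambda u-F(u)$ is then an analytic diffeomorphism between neighbourhoods of $0$ in $Y_{i+1}$ and $Y_i$.

Put $v=\Theta(u)$. Since $v_t=(\Lambda-A(u))u_t$, the equation becomes

$$
v_t=\mathsf A(v)v+\mathsf f(v),\qquad \mathsf A(v)=A(u),\qquad\mathsf f(v)=\Lambda(\Lambda-A(u))u-\Lambda v . \tag{13}
$$

By Lemma 1, on a small ball of $Y_i$ the map $\mathsf f$ is Lipschitz into $Y_i$. On the same ball, $\mathsf A$ is Lipschitz into $\mathcal L(Y_{j+1},Y_j)$ for all $j\le i$.

For small $v\in Y_{n-1}$, the operator $\Lambda-\mathsf A(v):Y_{j+1}\to Y_j$ is still invertible for $j\le n-1$. By Lemma 4 and the Lumer–Phillips theorem, $\mathsf A(v)$ generates a semigroup on $Y_0$. For $j\le n$, this semigroup is bounded by $e^{C_0\tau}$ on $Y_j$ in the equivalent norm $|(\Lambda-\mathsf A(v))^j\,\cdot\,|_u$. These norms are Lipschitz in $v\in Y_{n-1}$. So Kato's theorem applies, with $X=Y_{n-1}$ and $Y=Y_n$, along any small Lipschitz path in $Y_{n-1}$.

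Put $v^a=\Theta(u^a)\in C^1([0,T];Y_{n+1})$ and $v=v^a+w$. Then (13) reads $w_t=\mathsf A(v^a+w)w+\mathsf r(w)$, where

$$
\mathsf r(w)=\big(\mathsf A(v^a+w)-\mathsf A(v^a)\big)v^a+\mathsf f(v^a+w)-\mathsf f(v^a)-(\Lambda-A(u^a))\big(u^a_t-F(u^a)\big).
$$

We have $\|\mathsf r(w)\|_n\le C(\|w\|_n+\epsilon)$, and $\mathsf r$ is Lipschitz in $Y_{n-1}$.

Let $\mathcal W$ be the set of real paths $w$ that are $1$-Lipschitz in $Y_{n-1}$ and satisfy $w(0)=0$ and $\|w(t)\|_n\le\epsilon e^{\beta t}$. By weak lower semicontinuity, $\mathcal W$ is complete for the norm $\sup_te^{-\beta t}\|w(t)\|_{n-1}$. For $w\in\mathcal W$, solve

$$
\tilde w_t=\mathsf A(v^a+w)\tilde w+\mathsf r(w),\qquad\tilde w(0)=0 .
$$

As long as $r$ and $\epsilon e^{\beta T}$ are small, Duhamel's formula gives

$$
\|\tilde w(t)\|_n\le C\beta^{-1}\epsilon e^{\beta t},\qquad \|\tilde w_t\|_{n-1}\le C\epsilon e^{\beta T},
$$

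with $C$ depending on $T$ but not on $\beta\ge1$.

The difference $\tilde w_1-\tilde w_2$ solves the linear equation with operator $\mathsf A(v^a+w_1)$ and forcing

$$
\big(\mathsf A(v^a+w_1)-\mathsf A(v^a+w_2)\big)\tilde w_2+\mathsf r(w_1)-\mathsf r(w_2).
$$

This forcing is bounded in $Y_{n-1}$ by $C\|w_1-w_2\|_{n-1}$. So $w\mapsto\tilde w$ has Lipschitz constant at most $C/\beta$.

Choosing $\beta$ large and then $\epsilon_T$ small, we obtain a contraction of $\mathcal W$. Its fixed point gives the solution $u=\Theta^{-1}(v^a+w)$. ∎

*Proof of Theorem 3.* Fix an integer $n\ge s$. Let $F^{(i)}$ be the vector fields at the translates that converge to the tail. Let $F^{\rm per}$ be the vector field at the tail. We claim that, for $u$ in a fixed small ball of $Y_{n+2}$,

$$
F^{(i)}(u)\to F^{\rm per}(u)\quad\text{in }Y_{n+1},\ \text{ uniformly on compact sets.} \tag{14}
$$

The background coefficients in (1) and (4) are bounded with all derivatives, uniformly in $i$, and they converge locally uniformly. So the corresponding multiplication operators converge strongly on every Sobolev space. By (5), the solution operators $\mathcal S$ also converge strongly. Each Taylor coefficient of $F^{(i)}$ is a finite combination of these operators, of products, and of fixed bounded operators. It therefore converges pointwise. The Taylor series converge uniformly in $i$, and the maps $F^{(i)}$ are uniformly Lipschitz. This proves (14).

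Apply Theorem 1 to the tail, with a sufficiently large Sobolev index. We obtain a solution $u^{\rm per}$ of $u_t=F^{\rm per}(u)$ on $(-\infty,0]$ such that

- $u^{\rm per}$ stays in the ball where (14) holds;
- its norm in $C^1((-\infty,0];Y_{n+2})$ is at most the constant $r$ of Proposition 5;
- $\|u^{\rm per}(t)\|_{H^s}\le e^{\gamma t}$ and $2\kappa:=\|\zeta^{\rm per}(0)\|_{L^\infty}>0$.

Given $\delta$, put $T=\gamma^{-1}\log(1/\delta)$ and $u^a(t)=u^{\rm per}(t-T)$. By (14), $u^a_t-F^{(i)}(u^a)\to0$ in $C([0,T];Y_{n+1})$. For large $i$, Proposition 5 gives a solution of $u_t=F^{(i)}(u)$ with $\|u(0)\|_{H^s}\le\delta$ and $\|\zeta(T)\|_{L^\infty}\ge\kappa$. Translating back proves the theorem. ∎

## 6. Proof of Theorem 4

**The dispersion relation.** The difference $\Omega(\nu)-c\nu$ has the sign of
$$D(\nu)=g+\sigma\nu^2-c^2\nu\coth h\nu .$$
The function $D$ is strictly convex in $\nu^2$, because

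$$
\nu\coth h\nu=\frac1h+\frac2h\sum_{n\ge1}\frac{\nu^2}{\nu^2+(n\pi/h)^2}.
$$

We have $D(k)=0$. If $c^2\ge gh$, then $D(0)\le0$, and so $D(k/2)<0$, which is (2). In general, (2) and convexity give

$$
\Omega(\nu)>c\nu\qquad\text{for }\nu>k. \tag{15}
$$

**The shape of the wave.** Take a periodic wave as in the theorem. Rescale lengths so that its wave number is $k$, and shift $z$ so that $\eta_*$ has mean zero. From now on $g,\sigma,h$ denote the resulting parameters, and $-c$ denotes the mean of $\psi_*'$. These numbers differ from the reference values by $O(\epsilon_0)$. All estimates below are uniform for small $\epsilon_0$.

The function $U=(\eta_*,\psi_*+cx)$ is periodic and small in $Z_3$. We may assume that it has mean zero. It satisfies $F^\flat(U)=(0,\text{const})$, where $F^\flat$ is the vector field at the uniform stream.

Lemma 1 holds, with the same proof, for periodic functions. The linear part $A^\flat$ of $F^\flat$ is given by (9). With $G_0=|D|\tanh(h|D|)$, the quadratic part is

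$$
N^\flat(\zeta,\varphi)=\Big(-\nabla\cdot(\zeta\nabla\varphi)-G_0(\zeta G_0\varphi),\ \ \tfrac12(G_0\varphi)^2-\tfrac12|\nabla\varphi|^2\Big). \tag{16}
$$

By (15), $A^\flat$ is uniformly invertible on the harmonics $e^{inkx}$ with $|n|\ge2$. So these harmonics of $U$ are $O(\|U\|^2)$. On the harmonics $n=\pm1$, the first equation determines the second component from the first, up to $O(\|U\|^2)$. After a translation, therefore,

$$
U=aU_1+O(a^2),\qquad U_1=\Big(\cos kx,\ \frac{ck}{\tau_0}\sin kx\Big),\qquad\tau_0=k\tanh hk .
$$

Here $a>0$, since $U\ne0$.

**A resonant pair.** Put $\omega=ck/2$. By (2), there is $\ell>0$ such that $\nu=\sqrt{k^2/4+\ell^2}$ satisfies $\Omega(\nu)=\omega$. Let $\tau=\nu\tanh h\nu$ and $\mathbf k=(k/2,\ell)$.

On this fibre the longitudinal frequencies are $\xi\in k/2+k\mathbb Z$. By (9) and (15), $A^\flat$ has a semisimple double eigenvalue $0$ there, uniformly separated from the rest of the spectrum. The eigenvectors are

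$$
v_\pm=\big(1,\ \mp i\omega/\tau\big)\,e^{\pm ikx/2+i\ell y}.
$$

The spectral projection of $(\alpha_1,\alpha_2)e^{ikx/2+i\ell y}$ is $\frac12(\alpha_1+i\tau\alpha_2/\omega)\,v_+$.

The linearization at the wave is
$$A^\flat+a\,DN^\flat(U_1)+O(a^2)$$
in $\mathcal L(Z_3,Z_2)$ on this fibre. The coefficient of $e^{ikx}$ in $U_1$ is $(\frac12,-i\omega/\tau_0)$. By (16), the coefficient of $e^{ikx/2+i\ell y}$ in $DN^\flat(U_1)v_-$ has components

$$
\alpha_1=\Big(\ell^2-\frac{k^2}4-\tau^2\Big)\frac{i\omega}{2\tau}-\Big(\frac{k^2}2-\tau\tau_0\Big)\frac{i\omega}{\tau_0},\qquad \alpha_2=\Big(\tau\tau_0-\frac{k^2}2\Big)\frac{\omega^2}{\tau\tau_0}.
$$

Its projection is $\beta v_+$, where

$$
\beta=-\frac{i\omega\tau}4\,I,\qquad I=\frac{k^2/2-\nu^2}{\tau^2}+\frac{2k^2}{\tau\tau_0}-3 .
$$

Complex conjugation combined with $y\mapsto-y$ commutes with the linearization and exchanges $v_+$ and $v_-$. So the other off-diagonal entry is $\bar\beta$. The diagonal entries vanish, because $U_1$ shifts frequencies by $\pm k$.

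By perturbation theory for a semisimple eigenvalue, the two small eigenvalues of $A_{\mathbf k}$ are those of a matrix

$$
a\begin{pmatrix}0&\beta\\\bar\beta&0\end{pmatrix}+O(a^2). \tag{17}
$$

**The coefficient never vanishes.** By continuity, it suffices to show that $I>0$ at the reference parameters, where $\Omega(k)=2\Omega(\nu)$. Put
$$r=k/\nu>1,\qquad \mu=\frac{\tanh hk}{\tanh h\nu}.$$
Since $\tanh$ is increasing and concave, $1\le\mu\le r$. The resonance condition gives

$$
4=\frac{g+\sigma k^2}{g+\sigma\nu^2}\,r\mu\le r^3\mu .
$$

Hence $r^4\ge4$, so the first term of $I$ is nonnegative. Also $(r\mu)^3\ge4$, so

$$
\frac{k^2}{\tau\tau_0}=\frac{r\mu}{\tanh^2hk}\ge4^{1/3}.
$$

Therefore $I\ge2\cdot4^{1/3}-3>0$.

For small $\epsilon_0$, (17) now gives an eigenvalue
$$\lambda_0=\frac{\omega\tau I}{4}\,a+O(a^2)$$
with positive real part. The last assertion of Theorem 4 follows from Theorem 3. ∎

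## 7. The fifth-order KP model

In a moving frame, a perturbation $u$ of a wave $u_*(x)$ of the model in [HW] satisfies

$$
u_t=\mathcal Lu+\partial_x\big(u_*u+\tfrac12u^2\big). \tag{18}
$$

Here $\mathcal L$ is the skew-adjoint Fourier multiplier with symbol $i\varpi$, where $\varpi=\xi^5-\xi^3-c\xi+\ell^2/\xi$. Solutions are understood through Duhamel's formula. Nonlinear instability is defined as before, with $u$ in place of $\zeta$.

**Theorem 5.** *The generalized solitary waves of [HW, Theorem 3] are nonlinearly unstable under (18).*

*Proof.* First let $u_*$ be the periodic tail. By [HW, Theorem 1], the linearization has a solution $e^{\lambda_0t+i\ell y}v(x)$ with $\lambda_0>0$, $\ell\neq0$ and $v\ne0$ co-periodic. Integrating the eigenvalue equation over a period shows that $v$ has mean zero.

The operator $\mathcal K(\lambda)=(\lambda-\mathcal L)^{-1}\partial_x$ has symbol $i\xi/(\lambda-i\varpi)$. This symbol is bounded by $|\xi|/\operatorname{Re}\lambda$, so it extends continuously by zero to $\xi=0$. For large $|\xi|$ we have $|\varpi|\ge|\xi|^5/2$. Separating the cases $|\xi|^5\le4|\lambda|$ and $|\xi|^5\ge4|\lambda|$ gives
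$$\|\mathcal K(\lambda)\|\le C|\lambda|^{-4/5}\qquad\text{for large }|\lambda|\le m\operatorname{Re}\lambda .$$
The fibres of $\mathcal K$ are compact, holomorphic in $\operatorname{Re}\lambda>0$, and jointly norm continuous in $(\lambda,\mathbf k)$.

Put $\mathcal D(\lambda)=1-\mathcal K(\lambda)u_*$. Carry out Step 1 of Section 4 with the spectrum replaced by the set where $\mathcal D_{\mathbf k}(\lambda)$ is not invertible. The mode above belongs to this set.

These singular points are isolated in $\lambda$, by the analytic Fredholm theorem. They persist under small changes of $\mathbf k$, by the maximum principle applied to $\mathcal D_{\mathbf k}^{-1}$. So we may take $\xi_1\notin(2\pi/L)\mathbb Z$. Near such a point,
$$\lambda-A_{\mathbf k}=(\lambda-\mathcal L_{\mathbf k})\mathcal D_{\mathbf k}(\lambda)$$
is norm continuous from $H^{s+5}$ to $H^s$. Step 2 then gives a localized linear solution $\check f_1$ with $\check f_1(0)\ne0$.

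Steps 3 and 4 now solve

$$
f=\epsilon f_1+\tfrac12\mathcal D^{-1}\mathcal K\,(f*f)
$$

among $H^s$-valued densities. Since $e^{\lambda t}(\lambda-\mathcal L)^{-1}=\int_{-\infty}^te^{(t-\tau)\mathcal L}e^{\lambda\tau}d\tau$, the function $\check f$ solves (18). Thus the conclusion of Theorem 1 holds for the tail, for every $s$.

Now fix an integer $s\ge4$. Let $u^a\in C([0,T];H^{s+1})$ be a time translate of this solution, as in Section 5. Let $u_*^{(i)}$ be translates of the generalized solitary wave that converge to the tail $u_*$. The correction $w$ must satisfy $w(0)=0$ and

$$
w_t=\mathcal Lw+\partial_x\big((u_*^{(i)}+u^a)w+\tfrac12w^2\big)+\mathsf r_i,\qquad\mathsf r_i=\partial_x\big((u_*^{(i)}-u_*)u^a\big).
$$

Here $\mathsf r_i\to0$ in $C([0,T];H^s)$. Since $\mathcal L$ is skew-adjoint on $H^s$, the standard energy method for Burgers' equation gives local existence and

$$
\tfrac{d}{dt}\|w\|_{H^s}\le C(1+\|w\|_{H^s})\|w\|_{H^s}+\|\mathsf r_i\|_{H^s},
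$$

with $C$ independent of $i$. So $w$ exists on $[0,T]$ for large $i$, and tends to zero as $i\to\infty$. We conclude as in the proof of Theorem 3. ∎
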